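\documentclass[reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,mathtools,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\rt}{\rho^{(2)}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[The topological slice genus is not computable]{The topological slice genus and doubly slice genus\\ of knots are not computable}
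\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm computes the topological slice genus of a knot in the 3-sphere, and that none computes the topological doubly slice genus. In fact, for each sufficiently large $g$ it is undecidable whether a knot bounds a locally flat surface of genus $g$ in the 4-ball. We use signatures and duality in a tower of covers of the surface exterior to give a new lower bound, which is sensitive to the word problem in a finitely presented group. The matching upper bound comes from a theorem of Freedman and Quinn.
\end{abstract}

\maketitle

\section{Introduction}

We work throughout with compact, oriented topological manifolds and locally flat embeddings. The \emph{slice genus} $g_4(K)$ of a knot $K\subset S^3$ is the least genus of a surface in $D^4$ bounded by $K$. The \emph{doubly slice genus} $g_{ds}(K)$ of Livingston and Meier \cite{LM} is the least genus of an unknotted surface in $S^4$ that meets the equator transversely in $K$. When $K$ has Arf invariant zero, its \emph{stabilising number} $\sn(K)$ is the least $n$ such that $K$ bounds a null-homologous disc in $D^4\#n(S^2\times S^2)$. We have
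\[
2\sn(K)\leq 2g_4(K)\leq g_{ds}(K),
\]
where the first inequality is a theorem of Conway and Nagel \cite{CN}.

These numbers are found in practice by making an obstruction meet a construction. For example, Orson and Powell \cite{OP} showed that $g_{ds}(K)\geq|\sigma_\omega(K)|$ for every Levine--Tristram signature $\sigma_\omega$, and determined $g_{ds}$ for infinite families of slice knots by comparison with McDonald's upper bound from band moves \cite{McD}. One would like to know whether good enough obstructions and constructions could do the same for every knot. We show that they cannot.

\begin{theorem}\label{thm:main}
There is an integer $g_0$ such that, for each fixed $g\geq g_0$, no algorithm decides from a diagram of a knot $K\subset S^3$ whether $g_4(K)\leq g$. The same is true of the condition $g_{ds}(K)\leq 2g+1$, and of the condition that $K$ bounds a null-homologous disc in $D^4\#g(S^2\times S^2)$. In particular $g_4$, $g_{ds}$ and $\sn$ are not computable.
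\end{theorem}

Our argument does not apply to the smooth versions of these invariants. It also needs $g$ to be large, so it does not settle whether sliceness or double sliceness is decidable.

The main ingredient is a new lower bound. Fix the prime $p=5$ and write $\Lambda=\Z[t^{\pm1}]$. Given positive integers $k$ and $d$, put
\[
k_i:=6^{i-1}k,\qquad \Phi_i:=t^{2k_i}-t^{k_i}+1,\qquad \Phi:=\Phi_1\Phi_2\cdots\Phi_d.
\]
A \emph{tower} is a semidirect product $P\rtimes\langle t\rangle$, where $\langle t\rangle$ is infinite cyclic and $P$ is a finite $p$-group with $t$-invariant normal subgroups $P=P_1\supset\cdots\supset P_{d+1}=1$, such that $P_i/P_{i+1}$ is abelian and is annihilated by $\Phi_i$. The \emph{Alexander module} of a group $G$ with abelianisation $\langle t\rangle$ is the $\Lambda$-module $G'/G''$. We write $\pi_R$ for the group of a knot $R$, and $\mu$ for a meridian and its images. The satellite operation of \emph{infection} is recalled in Section~\ref{sec:defects}.

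\begin{theorem}\label{thm:bound}
Let $R$ be a knot with Alexander module $(\Lambda/\Phi)^{2g+2}$. Let $\eta_1,\dots,\eta_s\in\pi_R'$ be such that $G:=\pi_R/\langle\!\langle\eta_1,\dots,\eta_s\rangle\!\rangle$ has Alexander module $\Lambda/\Phi$. Then there is a knot $J$ of Arf invariant zero with the following property. For any $\gamma\in\pi_R'$, let $K$ be obtained from $R$ by infection with $J$ along $\eta_1,\dots,\eta_s,\gamma$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $\sn(K)\geq g$, $g_4(K)\geq g$ and $g_{ds}(K)\geq 2g+1$.
\item If $\gamma$ has nontrivial image under a homomorphism from $G$ to a tower that sends $\mu$ to $t$, then $\sn(K)\geq g+1$ and $g_4(K)\geq g+1$.
\end{enumerate}
\end{theorem}

The idea is as follows. Large signatures of $J$ force all the infection curves to die in certain solvable quotients of the group of any genus $g$ surface for $K$. Killing $\eta_1,\dots,\eta_s$ in the Alexander module already uses all of the genus, and we show that then nothing can die in the higher covers except consequences of the $\eta_j$. The hypotheses leave $G$ flexible enough to simulate a computer, and this gives the following examples. Recall that disjoint sets $N_+,N_-\subset\N$ are \emph{recursively inseparable} if no decidable set contains $N_+$ and is disjoint from $N_-$.

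\begin{theorem}\label{thm:examples}
There are recursively inseparable sets $N_\pm\subset\N$ and an integer $g_0\geq1$ such that, for each $g\geq g_0$, there is a computable sequence of knot diagrams $K_m$ with
\begin{align*}
\sn(K_m)=g_4(K_m)&=g, & g_{ds}(K_m)&=2g+1 &&\text{for }m\in N_+,\\
\sn(K_m)=g_4(K_m)&=g+1, & g_{ds}(K_m)&=2g+2 &&\text{for }m\in N_-.
\end{align*}
\end{theorem}

\begin{proof}
In Proposition~\ref{prop:G} we find $N_\pm$, $g_0$, $k$ and $d$, and for $g\geq g_0$ a finitely presented group $G$ with Alexander module $\Lambda/\Phi$, together with a computable sequence of commutators $\gamma_m$. For $m\in N_+$ the element $\gamma_m$ is trivial in $G$, and for $m\in N_-$ it survives in a tower. In Proposition~\ref{prop:R} we find a knot $R$ with Alexander module $(\Lambda/\Phi)^{2g+2}$ that bounds two surfaces in $D^4$. The first has genus $g$, and its exterior has group $G$, onto which $\pi_R$ surjects. The second has genus $g+1$, and its exterior has group $\Z$.

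Fix normal generators $\eta_1,\dots,\eta_s$ of $\ker(\pi_R\to G)$, and take $J$ from Theorem~\ref{thm:bound}. Fix also lifts to $\pi_R$ of the generators of $G$, so that the $\gamma_m$ become words in the Wirtinger generators of a diagram of $R$. Given $m$, draw curves representing $\eta_1,\dots,\eta_s,\gamma_m$ in this diagram, and change crossings among these curves to make them an unlink. Infection with $J$ along them gives $K_m$. This procedure is an algorithm. The knot $K_m$ has Alexander polynomial $\Phi^{2g+2}$, so its Arf invariant is zero, and Theorem~\ref{thm:bound} gives all the required lower bounds.

By Proposition~\ref{prop:upper}, a surface persists, with the same genus and group, under infection along curves that are null-homotopic in its exterior. So every $K_m$ bounds a surface $F'$ of genus $g+1$ with group $\Z$. For $m\in N_+$ it also bounds a surface $F$ of genus $g$ onto whose group $\pi_{K_m}$ surjects. By the Seifert--Van Kampen theorem, the closed surfaces $F'\cup F'$ and $F\cup F'$ in $S^4$ have group $\Z$. They have genus at least $3$, so they are unknotted by the next theorem.
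\end{proof}

\begin{theorem}[Conway--Powell {\cite[Theorem 1.1]{CP}}]
A closed orientable surface in $S^4$ of genus at least $3$, whose complement has fundamental group $\Z$, is unknotted.
\end{theorem}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:examples}, since an algorithm for any of the three conditions would separate $N_+$ from $N_-$.

\begin{corollary}
Suppose that, given a diagram of $K$, one algorithm lists lower bounds for $g_4(K)$ and another lists upper bounds, each for as long as it likes. Then there is a diagram for which the two lists have no number in common. The same holds for $g_{ds}$.
\end{corollary}

\begin{proof}
Otherwise we could compute the invariant by running both algorithms until they agree.
\end{proof}

\subsubsection*{Connections to previous work}

The Seifert genus is computable by normal surface theory; see \cite{AHT}. The lack of a known algorithm for the slice genus is recorded by Dehornoy, Lunel and de Mesmay \cite{DLM}, who prove a decidability result for Hopf arborescent links. De Mesmay, Rieck, Sedgwick and Tancer \cite{MRST} showed that the $4$-ball Euler characteristic of links is NP-hard. Undecidability in dimension four goes back to Markov \cite{Mar}, whose inputs are $4$-manifolds with prescribed fundamental groups. Here the input is a classical knot, whose group has solvable word problem, and the difficulty is to control the group of an unknown surface.

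Chen \cite{Chen} bounded $g_{ds}$ using Casson--Gordon invariants, and Kim and Kim \cite{KK} recently did so using $L^2$-signatures. Section~\ref{sec:defects} follows the $L^2$-signature method of Cochran, Orr and Teichner \cite{COT1,COT2,CT}, as extended to positive genus and to groups with torsion by Cha and Orr \cite{Cha08,CO,Cha14}. Iterated $p$-covers were used in link concordance by Cha \cite{Cha10}. The new step is Lemma~\ref{lem:kernel}, which determines exactly the kernel of the inclusion on twisted homology. It plays the part that Stallings' theorem \cite{Sta} plays for homology cobordisms. Our upper bound adapts to surfaces a construction of slice discs by Cochran, Friedl and Teichner \cite{CFT}.

Proposition~\ref{prop:H} is a version of theorems of Slobodskoi \cite{Slo} and Kharlampovich \cite{Kh81,Kh83}. We prove it in the form we need, using Kharlampovich's way of encoding counter machines and a device of Baumslag \cite{Bau}. Lemma~\ref{lem:tower} uses the wreath product embeddings of Neumann and Neumann \cite{NN} and of Krasner and Kaloujnine \cite{KrK}.

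\subsection*{Outline}

Section~\ref{sec:defects} uses signature defects to show that the infection curves must die. Section~\ref{sec:lower} shows that nothing else dies, and proves Theorem~\ref{thm:bound}. The groups needed for Theorem~\ref{thm:examples} are built in Section~\ref{sec:groups}, and the knots and surfaces in Section~\ref{sec:surfaces}.

\section{Signature defects of infected knots}\label{sec:defects}

Write $E_K$ for the exterior of a knot $K$, based at a point of its boundary, and $M_K$ for the $0$-surgery. Our commutator convention is $[a,b]=aba^{-1}b^{-1}$.

Let $R$ and $J$ be knots. Given finitely many elements of $\pi_R'$, choose curves in $E_R$ that represent them up to conjugacy and form an unlink in $S^3$. Replace a tubular neighbourhood of each curve by a copy of $E_J$, so that the meridian of $J$ is glued to the longitude of the curve, and the longitude of $J$ to its meridian. The ambient manifold is still $S^3$, and $R$ becomes a knot $K$, obtained by \emph{infection with $J$}. We regard the infection curves as elements of $\pi_K'$ by taking their longitudes. Collapsing each copy of $E_J$ to a solid torus gives a map $E_K\to E_R$. This map preserves the infection curves, is onto on fundamental groups, and is an isomorphism on Alexander modules.

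\begin{definition}
A \emph{spanning surface} for $K$ is a connected, null-homologous, properly embedded surface $F\subset D^4\#n(S^2\times S^2)$ with boundary $K$. Its \emph{complexity} is $h:=n+\operatorname{genus}(F)$.
\end{definition}

The exterior $X$ of a spanning surface has $H_1(X;\Z)\cong\Z$, generated by $\mu$, and $\chi(X)=2h$. We have $\partial X=E_K\cup(F\times S^1)$, where we frame $F$ so that $H_1(F\times\{1\};\Z)\to H_1(X;\Z)$ is zero.

\begin{definition}
A surjection $\psi\colon\pi_1(X)\to\Gamma=\Gamma^0\rtimes\langle t\rangle$ with $\psi(\mu)=t$ is \emph{admissible} if $\Gamma^0$ is a finite $p$-group in which only the identity commutes with $t$.
\end{definition}

Let $\rt(M,\psi)$ be the von Neumann $\rho$-invariant of a closed $3$-manifold $M$ and a homomorphism $\psi\colon\pi_1(M)\to\Gamma$. If $M=\partial W$ and $\psi$ extends over $W$, it equals the signature defect $\sigma^{(2)}_\Gamma(W)-\sigma(W)$. We use three known facts.
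\begin{enumerate}[label=(R\arabic*)]
\item For each $M$ there is a constant $C_M$ with $|\rt(M,\psi)|\leq C_M$ for all $\Gamma$ and $\psi$ \cite{CG}.
\item If $\Gamma=\Gamma^0\rtimes\Z$ with $\Gamma^0$ a finite $p$-group, then $|\sigma^{(2)}_\Gamma(W)|\leq\dim H_2(W;\F_p)$. This follows from \cite[Theorem 3.11]{Cha14}, since $\Gamma$ is amenable and lies in Strebel's class $D(\F_p)$ \cite[\S6]{CO}.
\item If $\psi\colon\pi_1(M_J)\to\Gamma$ has cyclic image of finite order $n$, then $\rt(M_J,\psi)=\frac1n\sum_{\omega^n=1}\sigma_\omega(J)$ \cite[\S8]{CO}.
\end{enumerate}

\begin{proposition}\label{prop:force}
Given a knot $R$ and an integer $g\geq 0$, let $J$ be the connected sum of $\ell$ right-handed trefoils, where $\ell$ is even and $\ell>C_{M_R}+4g$. Let $K$ be obtained from $R$ by infection with $J$ along any elements of $\pi_R'$. Let $X$ be the exterior of a spanning surface $F$ for $K$ of complexity $h\leq g$. Then every admissible $\psi\colon\pi_1(X)\to\Gamma$ kills all the infection curves.
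\end{proposition}

\begin{proof}
As in \cite[\S2]{OP}, glue the product of a handlebody and $S^1$ to $X$ along $F\times S^1$, to obtain $W$ with $\partial W=M_K$. The map $H_1(M_K;\Z)\to H_1(W;\Z)$ is an isomorphism and $\chi(W)=2h$, so $H_2(W)$ has dimension $2h$ over any field. The image of $\pi_1(F\times\{1\})$ under $\psi$ lies in $\Gamma^0$ and commutes with $t$, so it is trivial. Hence $\psi$ extends over $W$, and (R2) gives $|\rt(M_K,\psi)|\leq4g$.

The group of each copy of $E_J$ maps into $\Gamma^0$. Its image is nilpotent with cyclic abelianisation, so it is cyclic, generated by the image of the infection curve. In particular the longitudes of $J$ die, and $\psi$ determines homomorphisms $\psi_R$ on $\pi_1(M_R)$ and $\psi_j$ on the group of the $j$th copy of $M_J$. We have
\[
\rt(M_K,\psi)=\rt(M_R,\psi_R)+\sum_j\rt(M_J,\psi_j),
\]
by the argument of \cite[\S3]{COT2}, which we recall. Glue copies of $M_J\times I$ to $M_R\times I$, identifying the surgery solid tori with the neighbourhoods of the infection curves. The result is a cobordism over $\Gamma$ between the two sides of the formula. Each $M_J$ retracts to the core of its solid torus, and $\psi_j$ factors through this retraction, so the twisted $H_1$ of the solid torus injects into that of $M_J$. By the Mayer--Vietoris sequence, the twisted and untwisted $H_2$ of the cobordism come from its boundary. So both of its signatures vanish.

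If the $j$th curve dies, then $\rt(M_J,\psi_j)=0$. Otherwise its image has order $n\geq5$. The signatures of $J$ are all nonpositive, and they equal $-2\ell$ when $\operatorname{Re}\omega<1/2$. This holds for at least half of the $n$th roots of unity, so $\rt(M_J,\psi_j)\leq-\ell$ by (R3). If any curve survived, we would therefore have $|\rt(M_K,\psi)|\geq\ell-C_{M_R}>4g$.
\end{proof}

\section{A lower bound on $g_4$ and $g_{ds}$}\label{sec:lower}

Let $R$, $\eta_j$, $\gamma$ and $K$ be as in Theorem~\ref{thm:bound}, with $J$ as in Proposition~\ref{prop:force}. As $\ell$ is even, $J$ has Arf invariant zero. Put $E:=E_K$, and let $X$ be the exterior of a spanning surface $F$ for $K$ of complexity $h\leq g$.

Say that an admissible $\psi\colon\pi_1(X)\to\Gamma$ has \emph{level $i$} if $z:=t^{k_ip^a}$ is central in $\Gamma$ for some $a\geq0$. The abelianisation is admissible of level $1$. For the next four lemmas, fix an admissible $\psi$ of level $i\leq d$, such an element $z$, and an integer $e\geq1$. Define
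\[
u:=z-1+z^{-1},\quad S:=1+u\Z[u],\quad \Omega:=(\Z/p^e)[\Gamma],\quad \cR:=S^{-1}\Omega,\quad \cO:=S^{-1}\F_p[t^{\pm1}].
\]
The element $u$ is central and is fixed by the usual involution, so $\cR\to\cO$ is a surjection of rings with involution. Note that
\begin{equation}\label{eq:u}
zu=\Phi_i(t^{p^a})\equiv\Phi_i^{p^a}\pmod p.\tag{$\ast$}
\end{equation}
For a right $\cR$-module $V$, homology and cohomology with coefficients in $V$ are computed from $V\otimes_\cR C_*(X;\cR)$ and $\Hom_\cR(\ol{C_*(X;\cR)},V)$. Here the bar means that the involution is used to change sides. Coefficients on $E$ are restricted from $X$.

\begin{lemma}\label{lem:coeff}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item The ring $\cO$ is a principal ideal domain in which $t-1$ is a unit and $\Phi$ is a nonzero element of the Jacobson radical. Its field of fractions is $\cK:=\cO[u^{-1}]$.
\item The right module $\cR$ has a finite filtration with all quotients isomorphic to $\cO$.
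\item The groups $H_1(X;\F_p[t^{\pm1}])$ and $H_1(X;\Omega)$ are finite.
\end{enumerate}
\end{lemma}

\begin{proof}
If an irreducible $f\in\F_p[t^{\pm1}]$ does not divide $u$, then it divides $1-u^n\in S$ for some $n\geq 1$. If it divides $u$, then it divides no element of $S$. So the primes of $\cO$ are the irreducible factors of $u$. They divide $\Phi$ by \eqref{eq:u}, and $t-1$ is not among them since $u(1)=1$. This proves (i).

The right $\Gamma^0$-module $(\Z/p^e)[\Gamma^0]$ has a composition series with trivial factors $\F_p$, because $\Gamma^0$ is a $p$-group. Inducing up to $\Gamma$ gives a filtration of $\Omega$ with quotients $\F_p[t^{\pm1}]$, and localising gives (ii).

Since $H_1(X;\Z)\cong\Z$, the Milnor sequence shows that $t-1$ acts surjectively on the finitely generated module $H_1(X;\F_p[t^{\pm1}])$. This module is therefore torsion, and so finite. The filtration of $\Omega$ now gives (iii).
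\end{proof}

\begin{lemma}\label{lem:next}
Let $\Gamma_+$ be the quotient of $\pi_1(X)$ by the kernel of the natural map $\ker\psi\to H_1(X;\cR)$. Then $\psi_+\colon\pi_1(X)\to\Gamma_+$ is admissible of level $i+1$. Consequently the $\eta_j$ lie in $\ker\psi$ and vanish in $H_1(X;\cR)$.
\end{lemma}

\begin{proof}
Put $U:=H_1(X;\cR)=S^{-1}H_1(X;\Omega)$. A finite module surjects onto its localisation. So $U$ is a finite $p$-group and there is an extension $1\to U\to\Gamma_+\to\Gamma\to1$. Some power $u^n$ acts idempotently on $U$, and $1-u^n$ acts invertibly, so $u^nU=0$.

An element of $\Gamma_+^0$ that commutes with $t$ lies in $U$, because $\psi$ is admissible. It is then fixed by $u$, and hence trivial. So $\psi_+$ is admissible.

Since $u$ divides $z^6-1$, the action of $z^6$ on $U$ is unipotent. Thus for some $b$, conjugation by $z^{6p^b}$ is the identity on both $U$ and $\Gamma$. The $p^e$th power of such an automorphism of $\Gamma_+$ is the identity. As $k_{i+1}=6k_i$, this shows that $\psi_+$ has level $i+1$. The last sentence of the lemma is Proposition~\ref{prop:force} for $\psi_+$.
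\end{proof}

By Lemma~\ref{lem:next} we may choose $D_1,\dots,D_s\in H_2(X,E;\cR)$ with $\partial D_j=\eta_j\in H_1(E;\cR)$. We use the same names for their images with $\cO$ coefficients. Put $c:=\dim\cO/\Phi>0$, where dimensions are taken over $\F_p$.

Since $t-1$ is a unit in $\cO$, the homology and cohomology of $F\times S^1$ and $\partial F\times S^1$ vanish with coefficients in any $\cO$-module. With such coefficients, Poincar\'e duality therefore takes the form
\begin{equation}\label{eq:PD}
H_r(X)\cong H^{4-r}(X,E),\qquad H_r(X,E)\cong H^{4-r}(X).\tag{$\dagger$}
\end{equation}

\begin{lemma}\label{lem:count}
We have $h=g$. The module $H_2(X,E;\cO)$ is generated by $D_1,\dots,D_s$ together with the image of the torsion submodule $T\subset H_2(X;\cO)$.
\end{lemma}

\begin{proof}
All coefficients in this proof are $\cO$. By hypothesis $A:=H_1(E)\cong(\cO/\Phi)^{2g+2}$, and the $\eta_j$ span a submodule of dimension $(2g+1)c$ and codimension $c$. Since $H_2(E)=H_0(E)=0$, there is an exact sequence
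\[
0\to H_2(X)\to H_2(X,E)\xrightarrow{\ \partial\ }A\to H_1(X)\to H_1(X,E)\to0,
\]
whose last three modules are finite. Put $B:=H_2(X,E)/T$. By \eqref{eq:PD}, the module $H_r(X,E)$ is torsion for $r\neq2$, so $B$ has rank $\chi(X,E)=2h$.

By \eqref{eq:PD} and the Universal Coefficient Theorem, the torsion submodule of $H_2(X,E)$ has the same dimension as $H_1(X)$, and $T$ has the same dimension as $H_1(X,E)$. So the torsion submodule of $B$ has dimension
\[
\dim H_1(X)-\dim H_1(X,E)=\dim\im(A\to H_1(X))\leq c,
\]
where the inequality holds because the $\eta_j$ die in $H_1(X)$. It follows that $\dim B/\Phi B\leq(2h+1)c$.

Since $\Phi A=0$, the boundary map induces $B/\Phi B\to A$. This takes the span of the $D_j$ onto a module of dimension $(2g+1)c$. Hence $h=g$, and the $D_j$ generate $B/\Phi B$. By Nakayama's lemma they generate $B$.
\end{proof}

We now pass from $\cO$ to $\cR$. To do so we restate Lemma~\ref{lem:count} as an exactness property, which is inherited by extensions of coefficient modules.

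\begin{lemma}\label{lem:kernel}
The kernel of $H_1(E;\cR)\to H_1(X;\cR)$ is the $\cR$-submodule generated by $\eta_1,\dots,\eta_s$.
\end{lemma}

\begin{proof}
For a right $\cR$-module $V$ on which $u$ acts injectively, put $V_u:=V[u^{-1}]$ and $V_\infty:=V_u/V$, and define
\[
\cH(V):=H_2\big(C_*(X;V_u)/C_*(E;V)\big).
\]
There are maps, natural in $V$,
\[
V^s\xrightarrow{\ \delta\ }H_2(X,E;V)\xrightarrow{\ \alpha\ }\cH(V)\xrightarrow{\ \beta\ }H_2(X;V_\infty)\xrightarrow{\ \varepsilon\ }(V_\infty)^s.
\]
Here $\delta(v_1,\dots,v_s)=\sum v_j\otimes D_j$. The map $\varepsilon$ takes the Poincar\'e dual in $H^2(X,\partial X;V_\infty)$, restricts it to $(X,E)$, and evaluates it on $D_1,\dots,D_s$. The maps $\alpha$ and $\beta$ come from the short exact sequence
\[
0\to C_*(X,E;V)\to C_*(X;V_u)/C_*(E;V)\to C_*(X;V_\infty)\to0,
\]
so $\ker\beta=\im\alpha$. Call $V$ \emph{tight} if $\ker(\varepsilon\beta)=\im(\alpha\delta)$.

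We first show that $\cO$ is tight. Let $x\in\cH(\cO)$ satisfy $\varepsilon\beta(x)=0$. The $\cO$-module $\cK/\cO$ is injective, so \eqref{eq:PD} identifies $\beta(x)$ with a homomorphism
\[
f\colon\ol{H_2(X,E;\cO)}\to\cK/\cO.
\]
By assumption $f(D_j)=0$ for all $j$. The restriction of $f$ to $H_2(X;\cO)$ is dual to the image of $\beta(x)$ in $H_2(X,E;\cK/\cO)$. This class lifts to $H_2(X,E;\cK)$, because $x$ itself maps to that group. So the restriction of $f$ lifts to a homomorphism with values in $\cK$, and therefore vanishes on $T$. Lemma~\ref{lem:count} now gives $f=0$, so $x\in\im\alpha$. The map $\alpha$ kills $T$, since $H_2(X;\cO)\to\cH(\cO)$ factors through $H_2(X;\cK)$. A second use of Lemma~\ref{lem:count} gives $x\in\im(\alpha\delta)$.

Next let $0\to V'\to V\to V''\to0$ be exact, with $V'$ and $V''$ tight. Then $u$ acts injectively on $V$, the map $V'_\infty\to V_\infty$ is injective, and the complexes defining $\cH$ form a short exact sequence. So $\cH(V')\to\cH(V)\to\cH(V'')$ is exact. Let $x\in\cH(V)$ lie in $\ker(\varepsilon\beta)$. Since $V''$ is tight, after subtracting an element of $\im(\alpha\delta)$ we may assume that $x$ maps to zero in $\cH(V'')$. Then $x$ is the image of some $x'\in\cH(V')$, and $\varepsilon\beta(x')=0$ by injectivity of $V'_\infty\to V_\infty$. Since $V'$ is tight, $x'$ lies in $\im(\alpha\delta)$, and so does $x$. Thus $V$ is tight.

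By Lemma~\ref{lem:coeff}(ii), it follows that $\cR$ is tight. An element in the kernel of $H_1(E;\cR)\to H_1(X;\cR)$ has the form $\partial D$ with $D\in H_2(X,E;\cR)$. As $\beta\alpha(D)=0$, we have $\alpha(D)=\alpha\delta(v)$ for some $v\in\cR^s$. The boundary map $\partial$ is the composite of $\alpha$ and the connecting map $\cH(\cR)\to H_1(E;\cR)$. Hence $\partial D=\partial\delta(v)=\sum v_j\eta_j$.
\end{proof}

These lemmas let us climb a tower one step at a time.

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
For (i), apply the lemmas to the abelianisation, with $z=t^k$ and $e=1$, so that $\cR=\cO$. Lemma~\ref{lem:count} shows that no spanning surface has complexity less than $g$. This gives the bounds on $\sn$ and $g_4$.

If $g_{ds}(K)\leq2g$, then there are two surfaces of genus exactly $g$ whose union is unknotted. Let $X_1$ and $X_2$ be their exteriors. Since $\pi_1(X_1\cup_EX_2)\cong\Z$, the Mayer--Vietoris map
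\[
H_1(E;\cO)\to H_1(X_1;\cO)\oplus H_1(X_2;\cO)
\]
is onto. By Lemma~\ref{lem:kernel} its two components have the same kernel, which has codimension $c$. So its image has dimension $c$, while its target has dimension at least $2c$. This contradiction proves (i).

For (ii), suppose that $X$ is the exterior of a spanning surface of complexity at most $g$. Let $\theta\colon\pi_K\to\pi_R\to G\to P\rtimes\langle t\rangle$ be the given homomorphism to a tower. Thus $\theta(\eta_j)=1$ for all $j$, and $\theta(\gamma)\neq1$. We claim that for $1\leq i\leq d+1$ there is an admissible $\psi$ of level $i$ with
\[
\theta\big(\ker(\psi|_{\pi_K})\big)\subset P_i.
\]
For $i=1$ take the abelianisation. Suppose we have $\psi$ for some $i\leq d$. Choose $e$ so that $p^e$ annihilates $P_i/P_{i+1}$. We will show that the homomorphism $\psi_+$ of Lemma~\ref{lem:next} works for $i+1$.

Let $\wt E$ be the $\Gamma$-cover of $E$, which may be disconnected, so that $H_1(E;\Omega)=H_1(\wt E;\Z/p^e)$. Its base component has fundamental group $\ker(\psi|_{\pi_K})$. Define
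\[
\lambda\colon H_1(E;\Omega)\to P_i/P_{i+1}
\]
to be induced by $\theta$ on the base component, and zero on the other components. The deck transformation $t=\psi(\mu)$ preserves the base component and $\theta(\mu)=t$, so $\lambda$ commutes with $t$. By \eqref{eq:u}, the element $u$ acts nilpotently on $P_i/P_{i+1}$, so the elements of $S$ act invertibly. Thus $\lambda$ extends to $H_1(E;\cR)$. It vanishes on every lift of every $\eta_j$, because the lifts in the base component represent conjugates of $\eta_j$. So it vanishes on the $\cR$-submodule they generate.

Now let $w\in\pi_K$ die under $\psi_+$. Then $w\in\ker\psi$, and the class of $w$ in $H_1(E;\cR)$ dies in $H_1(X;\cR)$. By Lemma~\ref{lem:kernel} we have $\lambda(w)=0$, that is, $\theta(w)\in P_{i+1}$. This proves the claim.

Finally, take $\psi$ as in the claim for $i=d+1$. By Proposition~\ref{prop:force} it kills $\gamma$. Hence $\theta(\gamma)\in P_{d+1}=1$, which is a contradiction.
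\end{proof}

\section{Examples of groups}\label{sec:groups}

A \emph{two-counter machine} has a finite set of states, including a starting state $q_0$ and two halting states $q_+$ and $q_-$. A \emph{configuration} is a triple $\kappa=(q,n_1,n_2)$, where $q$ is a state and $n_1,n_2\geq0$ are the counters. Each state $q\neq q_\pm$ carries exactly one instruction, of one of two kinds.
\begin{enumerate}[label=(\alph*)]
\item Add one to $n_i$ and go to $q'$.
\item If $n_i>0$, subtract one from $n_i$ and go to $q'$; if $n_i=0$, go to $q''$.
\end{enumerate}
Write $\kappa\to\kappa'$ for one step of the machine. Let $N_\pm$ be the set of $m$ such that the machine reaches the state $q_\pm$ from $\kappa_m:=(q_0,m,0)$. Recursively inseparable pairs of recursively enumerable sets exist, and a two-counter machine can simulate any Turing machine, after a computable encoding of the input \cite[Chapter 14]{Min}. So we may fix a machine for which $N_+$ and $N_-$ are recursively inseparable.

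\begin{proposition}\label{prop:H}
There is a finitely presented group $H$ and a computable sequence of words $w_m$ with the following properties. If $m\in N_+$, then $w_m=1$ in $H$. If $m\in N_-$, then $w_m$ survives under a homomorphism to a finite $p$-group of derived length at most $4$.
\end{proposition}

\begin{proof}
Let $L$ be the free $\Z[x_1^{\pm1},x_2^{\pm1}]$-module with a generator $e_q$ for each state. Put $X_i:=x_i-1$, and $[\kappa]:=X_1^{n_1}X_2^{n_2}e_q$ for $\kappa=(q,n_1,n_2)$. We define finite sets $\cN_0,\cN_1,\cN_2\subset L$. The set $\cN_0$ consists of $e_{q_+}$, the element $e_q-pX_ie_{q'}$ for each instruction (a), and the element $X_ie_q-pe_{q'}$ for each instruction (b). For $i=1,2$, the set $\cN_i$ consists of the elements $e_q-pe_{q''}$ for the instructions (b) that test $n_i$. Put
\[
L_0:=\Z[x_1^{\pm1},x_2^{\pm1}]\,\cN_0,\qquad L_1:=\Z[x_2^{\pm1}]\,\cN_1,\qquad L_2:=\Z[x_1^{\pm1}]\,\cN_2.
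\]
If $\kappa\to\kappa'$, then $[\kappa]-p[\kappa']\in L_0+L_1+L_2$.

The group $H$ has generators $x_1,x_2,y_1,y_2,c_1,c_2$ and the $e_q$. Write $e_q(a,b)$ for $x_1^ax_2^be_qx_2^{-b}x_1^{-a}$. The first relations are:
\begin{enumerate}
\item $x_1,x_2,y_1,y_2$ commute;
\item $y_1e_qy_1^{-1}=e_q\,e_q(1,0)^{-1}e_q(2,0)$ and $y_2e_qy_2^{-1}=e_q\,e_q(0,1)^{-1}e_q(0,2)$;
\item $[e_q,e_{q'}(a,b)]=1$ for all states $q,q'$ and all $|a|,|b|\leq2$.
\end{enumerate}
These imply (3) for all $(a,b)$. Indeed, suppose it holds for four consecutive points among $(a-2,b),\dots,(a+2,b)$. Conjugating $[e_q,e_{q'}(a,b)]=1$ by $y_1$ shows that two products of three factors commute. Eight of the nine pairs of factors are known to commute, so the ninth pair does too, and this is (3) for the fifth point. The same argument with $y_2$ applies to columns. So there is a homomorphism $L\to H$ under which multiplication by $x_i$ becomes conjugation. Using it, we impose the remaining relations:
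\begin{enumerate}[resume]
\item the elements of $\cN_0$ are trivial, and $c_i$ commutes with the elements of $\cN_i$ for $i=1,2$;
\item $[c_1,c_2]=[c_1,x_2]=[c_2,x_1]=1$.
\end{enumerate}
Then $L_0$ dies in $H$, and $c_i$ centralises the image of $L_i$. Let $v_m$ be a word for $[\kappa_m]$, say $v_0=e_{q_0}$ and $v_{m+1}=[x_1,v_m]$. Put $w_m:=[c_2,[c_1,v_m]]$.

Suppose $m\in N_+$. Then $[\kappa_m]\in L_0+L_1+L_2$, so $v_m=l_2l_1$ in $H$, where $l_i$ commutes with $c_i$. Hence $[c_1,v_m]=[c_1,l_2]$. This commutes with $c_2$, so $w_m=1$.

Suppose $m\in N_-$, and let the machine halt in the configuration $\kappa_*$ after $r$ steps from $\kappa_m$. Put $\varphi(\kappa):=p^{j-r-1}\in\Q/\Z$ if $\kappa$ leads to $\kappa_*$ in $j$ steps, and $\varphi(\kappa):=0$ if it never does. Then $\varphi(\kappa)=p\varphi(\kappa')$ whenever $\kappa\to\kappa'$. Also $\varphi$ vanishes on configurations with state $q_+$, and $\varphi(\kappa_m)\neq0$. Only configurations within $r$ steps of $\kappa_*$ have $\varphi\neq0$, and there are finitely many of these. So for large $n$, the rule $[\kappa]\mapsto\varphi(\kappa)$ defines a homomorphism on the finite $p$-group $\ol L:=L/(p^n,X_1^n,X_2^n)L$. Let $\ol L_i$ be the image of $L_i$ in $\ol L$. The element $x_i^{-1}$ acts on $\ol L$ as a polynomial in $X_i$, so $\ol L_0+\ol L_1+\ol L_2$ is spanned by the elements $[\kappa]-p[\kappa']$ with $\kappa\to\kappa'$ and by the configurations with state $q_+$. Our homomorphism kills these, and therefore $[\kappa_m]\notin\ol L_0+\ol L_1+\ol L_2$.

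For $I\subset\{1,2\}$ put $V_I:=\ol L/(\ol L_0+\sum_{i\in I}\ol L_i)$, and let $V:=\bigoplus_IV_I$. Let $x_i$ act on $V_I$ by multiplication if $i\notin I$, and trivially if $i\in I$. Let $y_i$ act as $1-x_i+x_i^2$. These four automorphisms commute and are unipotent. Let $\epsilon_i\colon V\to V$ be the projection $V_I\to V_{I\cup\{i\}}$ on the summands with $i\notin I$, and zero on the others. Let $c_i$ act as $1+\epsilon_i$. The group $\mathcal{G}$ generated by these six automorphisms preserves the three-step filtration of $V$ by the size of $I$. It acts on the associated graded group through an abelian $p$-group, and the kernel of this action is a $p$-group of nilpotency class at most $2$. So $V\rtimes\mathcal{G}$ is a finite $p$-group of derived length at most $4$.

Send $e_q$ to its class in $V_\emptyset$. Relations (1)--(4) hold by construction. Relation (5) holds because $\epsilon_1$ commutes with $\epsilon_2$ and $x_2$, and $\epsilon_2$ commutes with $x_1$. The word $w_m$ maps to $\epsilon_2\epsilon_1[\kappa_m]\in V_{\{1,2\}}$, which is nonzero.
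\end{proof}

Write the presentation of $H$ as $\langle h_1,\dots,h_n\mid r_1,\dots,r_l\rangle$. From now on we take
\[
k:=4n,\qquad d:=5,\qquad g_0:=2l.
\]

\begin{lemma}\label{lem:tower}
Let $Q$ be a finite $p$-group of derived length at most $4$, and let $q_1,\dots,q_n\in Q$. There is a tower $P\rtimes\langle t\rangle$, an embedding $Q\subset P$, and an element $\xi\in P$ such that $q_i=[t^{2i-1}\xi t^{1-2i},\xi]$ for $1\leq i\leq n$.
\end{lemma}

\begin{proof}
Let $Q^+:=Q\wr\Z/|Q|$, and embed $Q$ in it as the constant functions. Let $f_i$ be the function $j\mapsto q_i^j$, and let $f_0$ be the generator of $\Z/|Q|$, which acts by $(f_0ff_0^{-1})(j)=f(j-1)$. Then $[f_i,f_0]=q_i$ for $1\leq i\leq n$. The $p$-group $Q^+$ has derived length at most $5$. Let $B_1,\dots,B_5$ be the successive quotients of its derived series.

Let $\zeta_i$ be a primitive $6^i$th root of unity, and put $A_i:=B_i\otimes\Z[\zeta_i]$. Let $\Theta$ be the finite $p$-group of permutations of $A_1\times\cdots\times A_5$ of the triangular form
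\[
a_i\mapsto a_i+\phi_i(a_1,\dots,a_{i-1}),\qquad 1\leq i\leq5,
\]
where the $\phi_i$ are arbitrary functions. A choice of coset representatives identifies the set $Q^+$ with $B_1\times\cdots\times B_5$, and left multiplication is triangular in these coordinates. Since $B_i$ is a direct summand of $A_i$, we obtain an embedding $Q^+\subset\Theta$, by leaving the complementary coordinates fixed.

Let $\Theta_i\subset\Theta$ be the normal subgroup defined by $\phi_1=\cdots=\phi_{i-1}=0$. Then $\Theta_i/\Theta_{i+1}$ is the additive group of functions $A_1\times\cdots\times A_{i-1}\to A_i$. Let $\varsigma$ be the automorphism of $\Theta$ given by conjugation with the permutation $(a_i)\mapsto(\zeta_ia_i)$. The $6^{i-1}$th power of this permutation fixes the first $i-1$ coordinates. So $\varsigma^{6^{i-1}}$ acts on $\Theta_i/\Theta_{i+1}$ as multiplication by a primitive sixth root of unity.

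Let $P\cong\Theta^k$ be the group of functions $\xi\colon\Z\to\Theta$ with $\xi(j+k)=\varsigma(\xi(j))$, and let $P_i$ consist of those with values in $\Theta_i$. Put $(t\xi t^{-1})(j):=\xi(j+1)$. Then $t^{k_i}$ acts pointwise as $\varsigma^{6^{i-1}}$, so $\Phi_i$ annihilates $P_i/P_{i+1}$. Thus $P\rtimes\langle t\rangle$ is a tower. Embed $Q\subset\Theta$ in $P$ as the factor at $j=0$.

Define $\xi$ on $0\leq j<k$ by $\xi(0)=f_0$, by $\xi(2i-1)=f_i$ for $1\leq i\leq n$, and by $\xi(j)=1$ otherwise. The commutator in the statement takes the value $[\xi(j+2i-1),\xi(j)]$ at $j$. For $j=0$ this is $q_i$. If $0<j<k$ and $\xi(j)\neq1$, then $j+2i-1$ is even and lies strictly between $0$ and $k$. So the value is trivial for all $0<j<k$.
\end{proof}

Fix $g\geq g_0$. Let $\bF$ be the free group on $\mu,a_0,\dots,a_g$, and let $\bF^0$ be the subgroup of words with exponent sum zero in $\mu$. Then $H_1(\bF^0)$ is the free $\Lambda$-module on $a_0,\dots,a_g$. For $v\in\bF^0$ define
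\[
\tau(v):=\mu v\mu^{-1},\qquad \Psi_i(v):=\tau^{2k_i}(v)\,\tau^{k_i}(v)^{-1}\,v,\qquad \Psi:=\Psi_5\circ\cdots\circ\Psi_1.
\]
In $H_1(\bF^0)$ we have $\Psi(v)=\Phi\cdot v$. In any quotient of $\bF$ in which $v$ commutes with $\mu$, we have $\Psi(v)=v$.

Put $y:=[a_0,\mu]$. For a word $w$ in $h_1,\dots,h_n$, let $\wh w\in[\bF^0,\bF^0]$ be the result of substituting $[\tau^{2i-1}(y),y]$ for each $h_i$. Let $s_0:=1$, and let $s_1,\dots,s_g$ be the list
\[
\wh r_1,\ \dots,\ \wh r_l,\quad a_0^{-1}\wh r_1a_0,\ \dots,\ a_0^{-1}\wh r_la_0,\quad 1,\ \dots,\ 1.
\]
Put $b_j:=\Psi(a_j)s_j^{-1}$ for $0\leq j\leq g$. These words have two properties that we will use:
\begin{equation}\label{eq:b}
b_j=a_j\ \text{ in }\bF/\langle\!\langle\mu\rangle\!\rangle,\qquad\qquad b_j=\Phi\cdot a_j\ \text{ in }H_1(\bF^0).\tag{$\ddagger$}
\end{equation}
Finally, define
\[
G:=\big\langle\mu,a_0,\dots,a_g\ \big|\ b_0,\dots,b_g,\ [\mu,a_1],\dots,[\mu,a_g]\big\rangle,\qquad \gamma_m:=[\mu,\wh w_m].
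\]

\begin{proposition}\label{prop:G}
The group $G$ has abelianisation $\Z$ and Alexander module $\Lambda/\Phi$. Adding the relation $[\mu,a_0]=1$ makes it infinite cyclic. If $m\in N_+$, then $\gamma_m=1$ in $G$. If $m\in N_-$, then $\gamma_m$ survives under a homomorphism from $G$ to a tower that sends $\mu$ to $t$.
\end{proposition}

\begin{proof}
By \eqref{eq:b}, the abelianisation is $\Z$ and the Alexander module is $\Lambda/\Phi\oplus(\Lambda/(\Phi,t-1))^g$. The second summand vanishes because $\Phi(1)=1$. For $j\geq1$ the generator $a_j$ commutes with $\mu$, so $a_j=\Psi(a_j)=s_j$ in $G$. If we add the relation $[\mu,a_0]=1$, then $a_0=\Psi(a_0)=1$ and all the $s_j$ become trivial. Only $\mu$ remains.

Since $s_1,\dots,s_g$ commute with $\mu$ in $G$, each $\wh r_j$ commutes with both $\mu$ and $a_0\mu a_0^{-1}$. The subgroup generated by these two elements contains every $\wh w$. If $m\in N_+$, then $w_m$ is a product of conjugates of the $r_j^{\pm1}$. So $\wh w_m$ is a product of the elements $\wh r_j^{\pm1}$, and $\gamma_m=1$.

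If $m\in N_-$, take $H\to Q$ from Proposition~\ref{prop:H}, and apply Lemma~\ref{lem:tower} to the images $q_i$ of the $h_i$. Since $\Phi_i(1)=1$, an element of $P_i$ that commutes with $t$ lies in $P_{i+1}$. So only the identity of $P$ commutes with $t$. The map $v\mapsto[v,t]$ from $P$ to itself is therefore injective, and hence bijective. Choose $v$ with $[v,t]=\xi$, and send
\[
\mu\mapsto t,\qquad a_0\mapsto v,\qquad a_j\mapsto1\quad(j\geq1).
\]
Each $\wh w$ maps to the image of $w$ in $Q\subset P$, so every $s_j$ maps to $1$. The operation $\Psi_i$ takes $P_i$ into $P_{i+1}$, so $\Psi$ is trivial on $P$. Thus all the relations of $G$ hold. The image of $\wh w_m$ is a nontrivial element of $P$, so it does not commute with $t$.
\end{proof}

\section{Examples of surfaces}\label{sec:surfaces}

By the \emph{group} of a surface we mean the fundamental group of its exterior. The next two propositions supply the knot $R$ and the upper bounds used in the proof of Theorem~\ref{thm:examples}.

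\begin{proposition}\label{prop:R}
There is a knot $R$ with Alexander module $(\Lambda/\Phi)^{2g+2}$ that bounds two surfaces in $D^4$: one of genus $g$ with group $G$, and one of genus $g+1$ with group $\Z$. The map $\pi_R\to G$ is onto and takes a meridian to $\mu$.
\end{proposition}

\begin{proof}
Start with the split union of an unknot $U$ and Hopf links $\alpha_j\cup\beta_j$, for $0\leq j\leq g$. Write $\alpha$ and $\beta$ for the unions of the $\alpha_j$ and of the $\beta_j$. Identify the group of the unlink $U\cup\alpha$ with $\bF$, so that $\mu$ is a meridian of $U$ and $\beta_j$ represents $a_j$. By the first part of \eqref{eq:b}, we can pass $\beta_j$ through $U$ finitely many times so that it represents $b_j$. This does not change the link $\alpha\cup\beta$.

Give all components of $\alpha\cup\beta$ the framing $0$. They lift to the infinite cyclic cover of $S^3\setminus U$. By the second part of \eqref{eq:b}, for suitable lifts their $\Lambda$-valued linking matrix is
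\[
\begin{pmatrix}0&\ol\Phi I\\ \Phi I&C\end{pmatrix},
\]
where $C$ is hermitian and vanishes at $t=1$.

We can arrange that $C=0$. Bring together strands of $\beta_i$, $\beta_j$ and $U$, where $i=j$ is allowed. Insert the pure braid in which the first strand travels along the commutator of the meridians of the other two. This braid becomes trivial when $U$ is deleted, so $\alpha\cup\beta$ is unchanged. It can also be undone by two crossing changes between the first two strands, so the classes of the components of $\beta$ in $\bF$ are unchanged. These two crossings have opposite signs and differ by a meridian of $U$. The move therefore adds $\pm t^a(t-1)$ to $C_{ij}$ and its conjugate to $C_{ji}$, where we may choose the sign and the integer $a$ freely. Every hermitian matrix that vanishes at $t=1$ is a sum of such changes.

Now regard the $\alpha_j$ as dotted circles, and attach $2$-handles along the $\beta_j$. The handles cancel in pairs, so the result is $D^4$, and $U$ becomes a knot $R$ in its boundary. The linking matrix presents the Alexander module of $R$. This is $(\Lambda/\Phi)^{2g+2}$, because $\ol\Phi$ is a unit multiple of $\Phi$. The standard disc for $U$ becomes a slice disc for $R$, whose exterior is obtained by also putting a dot on $U$. So the disc has group $\langle\mu,a_0,\dots,a_g\mid b_0,\dots,b_g\rangle$. The knot group surjects onto this, as the exterior has no handles of index greater than $2$.

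Adding an orientable tube to a surface, along an arc that represents an element $a$ of its group, raises the genus by one and adds the relation $[\mu,a]=1$ \cite{Boy}. Tubes along $a_1,\dots,a_g$ give the first surface. By Proposition~\ref{prop:G}, a further tube along $a_0$ gives the second.
\end{proof}

A subset of a manifold $Y$ is \emph{$\pi_1$-null} if every loop in the subset is null-homotopic in $Y$. We use the theorem that $\pi_1$-null transverse pairs of spheres can be embedded up to $s$-cobordism, which places no restriction on $\pi_1(Y)$.

\begin{theorem}[Freedman--Quinn {\cite[Theorem 6.1]{FQ}}]\label{thm:FQ}
Let $A_1,B_1,\dots,A_r,B_r$ be framed immersed $2$-spheres in the interior of a $4$-manifold $Y$, with $\pi_1$-null union. Suppose that $A_i$ and $B_i$ have intersection number $1\in\Z[\pi_1(Y)]$ for each $i$, and that all other intersection and self-intersection numbers vanish. Then $Y$ is $s$-cobordant, relative to its boundary, to $X\#r(S^2\times S^2)$ for some $4$-manifold $X$.
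\end{theorem}

\begin{proposition}\label{prop:upper}
Let a knot $R$ bound a surface $F_0\subset D^4$ with exterior $X_0$. Let $K$ be obtained from $R$ by infection with a knot $J$ of Arf invariant zero, along curves that are null-homotopic in $X_0$. Then $K$ bounds a surface in $D^4$ with the same genus and group as $F_0$. The map from $\pi_K$ to this group is the composite $\pi_K\to\pi_R\to\pi_1(X_0)$.
\end{proposition}

\begin{proof}
The Arf invariant detects the class of $M_J$ in $\Omega_3^{\mathrm{Spin}}(S^1)\cong\Z/2$. So $M_J$ bounds a spin $4$-manifold $W_J$ over $S^1$. After surgery on circles we may assume that $\pi_1(W_J)\cong\Z$, generated by a meridian of $J$. The intersection form on $H_2(W_J;\Z)$ is then even and unimodular. After connected sum with copies of the $\pm E_8$ manifold it has signature zero, and so is hyperbolic. Every class in $H_2(W_J;\Z)$ is spherical, since $\pi_1(W_J)\cong\Z$. Represent a hyperbolic basis by immersed spheres, and add local kinks to make their normal bundles trivial. The signed count of self-intersections of each sphere is then zero.

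For each infection curve, attach a copy of $W_J$ to $X_0$, identifying the surgery solid torus in $M_J$ with the tubular neighbourhood of the curve. Call the result $Y$. Then
\[
\partial Y=E_K\cup(F_0\times S^1).
\]
The core of each solid torus generates $\pi_1(W_J)$, so $\pi_1(Y)\cong\pi_1(X_0)$, and $\pi_K\to\pi_1(Y)$ is the stated composite. Each copy of $W_J$ is $\pi_1$-null in $Y$, because the infection curves are null-homotopic. So the union of all the spheres is $\pi_1$-null, and their intersection and self-intersection numbers over $\Z[\pi_1(Y)]$ agree with the integral ones. If there are $2r$ spheres in total, then $\chi(Y)=\chi(X_0)+2r$.

Theorem~\ref{thm:FQ} now gives a manifold $X$ with $\partial X=\partial Y$ and $\chi(X)=\chi(X_0)$, together with an isomorphism $\pi_1(X)\cong\pi_1(Y)$ that is compatible with the inclusions of the boundary. The manifold $X\cup(F_0\times D^2)$ has boundary $S^3$ and Euler characteristic $1$. It is simply connected, since $\mu$ normally generates $\pi_1(X_0)$. So it is contractible, and hence homeomorphic to $D^4$ by Freedman's theorem \cite{FQ}. In it, $F_0\times\{0\}$ is a locally flat surface with boundary $K$ and exterior $X$.
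\end{proof}

\end{document}
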